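\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\prf{\noindent{\bf Proof.\ \,}}
\def\prfe{\hspace*{\fill} $\Box$ \medskip}
\def\nn#1{\Vert #1 \Vert}
\def\jb#1{\langle #1 \rangle}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Tr{\mathrm{Tr}\,}
\def\ev{\mathbf{e}}

\begin{document}

\title{Unbounded solutions near the stable steady states
of the Schr\"odinger-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the repulsive Schr\"odinger-Poisson system for mixed
states has an infinite energy cascade in a three-dimensional periodic
box with Baire generic side lengths. For every $s>1$ there are solutions
whose $H^s$ norm tends to infinity as $t\to\infty$. They start
arbitrarily close in $H^s$ to any given homogeneous steady state,
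including the ones which are nonlinearly stable by the energy-Casimir
method. In the energy norm they remain close to the given state and
converge to another steady state, which does not lie in $H^s$. This
answers, for this system and these boxes, the analogue of Bourgain's
question on unbounded orbits of nonlinear Schr\"odinger equations on tori.
\end{abstract}

\section{Introduction}

In the mean-field approximation, an electron gas in a periodic box with a
fixed neutralizing background obeys the Schr\"odinger-Poisson system
\begin{equation}\label{schr}
i\partial_t\psi_j=-\Delta\psi_j+V\psi_j,
\end{equation}
\begin{equation}\label{poi}
-\Delta V=n-\int n,\qquad \int V=0,
\end{equation}
\begin{equation}\label{dens}
n={\sum}_j\lambda_j|\psi_j|^2 .
\end{equation}
The wave functions $\psi_j$ are orthonormal, and the occupation numbers
$\lambda_j\ge0$ have a finite sum, which we do not normalize. We write the
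side lengths of the box as $2\pi/\sqrt{\theta_1}$, $2\pi/\sqrt{\theta_2}$,
$2\pi/\sqrt{\theta_3}$ and rescale the box to $(\R/2\pi\Z)^3$ with total
measure one. Then
\[
\Delta=\theta_1\partial_1^2+\theta_2\partial_2^2+\theta_3\partial_3^2,
\]
and the plane waves $e_p(x)=e^{ipx}$, $p\in\Z^3$, form an orthonormal
basis. For the Cauchy problem of Schr\"odinger-Poisson systems see
\cite{BM}.

The density operator $R=\sum_j\lambda_j|\psi_j\rangle\langle\psi_j|$ solves
\begin{equation}\label{vn}
i\dot R=[-\Delta+V_R,R],
\end{equation}
where $V_R$ is the potential induced by the density $n_R$ of $R$. A
non-negative trace-class operator which is diagonal in the basis $(e_p)$
has constant density and is therefore a steady state. We call such states
{\em homogeneous}. Among them are the states $f(-\Delta)$ with a decreasing
equation of state $f$, such as the Boltzmann and Fermi-Dirac equilibria.

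{\sc Markowich, Rein}, and {\sc Wolansky} \cite{MRW} proved that steady
states with a decreasing equation of state are nonlinearly stable: an
energy-Casimir functional bounds the perturbation of the electric field in
$L^2$ for all time. They impose Dirichlet conditions, but their argument
is the same in a periodic box. This is a statement at the level of the
energy. Their state space, on the other hand, is defined by the finiteness
of
\[
E_s(t):={\sum}_j\lambda_j\nn{\psi_j(t)}_{H^s}^2
\]
for $s=2$, and the conservation laws do not control $E_s$ if $s>1$. Are the
steady states stable in the state space itself? Do nearby solutions at least
remain bounded there? We show that both answers are negative:

\smallskip
\noindent
{\em For $\theta$ in a dense $G_\delta$ set and every $s>1$, each
$H^s$ neighborhood of each homogeneous state contains initial data for
which $E_s(t)\to\infty$ as $t\to\infty$.}
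\smallskip

Whether a defocusing, energy subcritical Schr\"odinger equation on a compact
domain can have unbounded orbits is a basic question in the theory of weak
turbulence. {\sc Bourgain} \cite{B2} posed it for the cubic equation on the
torus. For that equation {\sc Colliander, Keel, Staffilani, Takaoka}, and
{\sc Tao} \cite{CKSTT} obtained growth by an arbitrarily large but finite
factor. Time estimates, irrational tori, and growth near quasi-periodic
solutions are treated in \cite{GK,GG,GHHMP}. Unbounded orbits are known for
modified nonlinearities \cite{H}, on the non-compact space
$\R\times\mathbb{T}^d$ \cite{HPTV}, for the integrable Szeg\H{o} equation
\cite{GeGr}, and for linear equations with a prescribed time dependent
potential \cite{B1,Ch,FR}. The recently announced blow-up on a
twelve-dimensional torus \cite{O} is a supercritical phenomenon. For
homogeneous mixed states on the whole space, stability and linear Landau
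damping are studied in \cite{LS} and \cite{BGLN}. To our knowledge, ours are
the first unbounded orbits of a defocusing, subcritical Schr\"odinger
equation on a compact domain in which the Laplacian and the interaction are
the physical ones and there is no forcing. We use infinitely many wave
functions, and we do not settle Bourgain's question for the scalar
equation.

We take from \cite{CKSTT} the use of resonant rectangles of frequencies,
from \cite{GG} the approximation of a torus by rational ones, and from
\cite{H,HPTV} the plan of superposing infinitely many finite cascades. On a
compact domain this plan meets a serious obstacle. The field left behind by
one cascade does not disperse, and it destroys the much weaker resonances
needed for the next one. Our main point is that for mixed states there are
cascades which leave no field behind: they lie on the stable manifold of a
homogeneous state. Such cascades can be joined by integrating from
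$t=\infty$, in the spirit of \cite{Ch,FR} and of the transition chains of
{\sc Arnol'd} \cite{A}.

In a single cascade one particle collides with $M$ slow partners in
succession and takes up their energy. This multiplies the contribution of
these particles to $E_s$ by a factor of order $M^{s-1}$. During each
collision the density oscillations of the particle and of its partner cancel
exactly. An arbitrarily weak field therefore suffices to drive the
collision, as a $\pi$-pulse drives a two-level atom \cite{AE}. We let this
field be emitted by a very light, unstable pair of beams which moves along a
homoclinic orbit, so that the field switches itself off.

Section~2 contains notation and two lemmas on decaying solutions. In
Section~3 we state the main theorem and deduce it from the existence of
single cascades. In Section~4 we construct a cascade for a finite dimensional
resonant system. In Section~5 we transfer it to (\ref{vn}), in the presence of
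a background whose mass is much larger than that of the cascade.

\section{Preliminaries}

For $p,q,\theta\in\R^3$ we write
\[
p\cdot_\theta q:=\theta_1p_1q_1+\theta_2p_2q_2+\theta_3p_3q_3,\quad
|p|_\theta^2:=p\cdot_\theta p,\quad
\jb{p}:=1+|p_1|+|p_2|+|p_3|,
\]
so that $\jb{p\pm q}\le\jb p\jb q$. Operators are identified with their
matrices in the basis $(e_p)$. For $s\ge0$ let $X_s$ be the real Banach space
of hermitian matrices, and $Y_s$ the algebra of functions, with finite norms
\[
\nn{R}_s:={\sum}_{p,q}\jb p^s\jb q^s|R(p,q)|,\qquad
|V|_s:={\sum}_k\jb k^s|\hat V(k)| .
\]
We use the same notation on other lattices of frequencies. Multiplication
by $V$ has the matrix $\hat V(p-q)$, and
\[
\hat V_R(k)=|k|_\theta^{-2}\,\hat n_R(k)
=|k|_\theta^{-2}\sum_{p-q=k}R(p,q),\qquad k\ne0 .
\]
Hence
\begin{equation}\label{alg}
\nn{[V,R]}_s\le2|V|_s\nn R_s,\qquad |V_R|_{s+2}\le C\nn R_s .
\end{equation}
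The free flow is a strongly continuous group of isometries of $X_s$, so
(\ref{vn}) is locally well posed in $X_s$. Solutions are always understood in
the mild sense.

Up to a constant, $\nn R_s$ dominates the trace norm of
$(1-\Delta)^{s/2}R(1-\Delta)^{s/2}$. For $R\ge0$ that trace norm is $E_s$,
which is comparable to $\sum_p\jb p^{2s}R(p,p)$. A solution satisfies
$R(t)=U(t)R(0)U(t)^*$ with the unitary propagator $U$ of $-\Delta+V_R$. Thus a
solution which converges to a homogeneous state is non-negative at all times,
and diagonalizing $R(0)$ yields a solution of (\ref{schr})--(\ref{dens}).

We will turn approximate solutions into exact ones on three occasions, by
the following version of the Lyapunov-Perron method. Let $Z$ be a real Banach
space, and let $A(t)$, $t\ge0$, be the sum of the generator of a strongly
continuous group and a bounded operator which is continuous in $t$. Put
\[
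\nn f_{(\beta)}:=\sup_{t\ge0}e^{\beta t}\nn{f(t)} .
\]
For $\beta>0$ and $K\ge\max\{1,1/\beta\}$ we call $A$ {\em $(\beta,K)$-solvable} if
\begin{itemize}
\item[(i)] its evolution operator has norm at most $Ke^{K|t-t'|}$,
\item[(ii)] there is a linear map which assigns to each continuous $f$ with
$\nn f_{(\beta)}<\infty$ a solution of $\dot\zeta=A\zeta+f$ with
$\nn\zeta_{(\beta)}\le K\nn f_{(\beta)}$.
\end{itemize}
No initial condition is imposed in (ii).

\begin{lemma}\label{correct}
Let $A$ be $(\beta,K)$-solvable, and let $N\in C^1(Z;Z)$ satisfy
$\nn{DN(\zeta)}\le K(\nn\zeta+\nn\zeta^2)$. There is a constant $C=C(K)$ with the
following property. If
\[
\dot\zeta_0=A\zeta_0+N(\zeta_0)+f,\qquad
\nn{\zeta_0}_{(\beta)}\le K,\qquad \nn f_{(\beta)}\le1/C,
\]
then $\dot\zeta=A\zeta+N(\zeta)$ has a solution with
$\nn{\zeta-\zeta_0}_{(\beta)}\le C\nn f_{(\beta)}$.
\end{lemma}

\prf
The difference $d=\zeta-\zeta_0$ has to solve
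\[
\dot d=Ad+N(\zeta_0+d)-N(\zeta_0)-f.
\]
Property (ii) also holds on $[T,\infty[$, since we can extend a right hand
side by its value at $T$. On the unit ball of the weighted norm on
$[T,\infty[$ the nonlinear term has Lipschitz constant at most
$2K(K+1)^2e^{-\beta T}$. Choose $T$ such that this equals $1/(2K)$. Then $T$ and
$e^{\beta T}$ are bounded in terms of $K$. The contraction principle yields a
solution on $[T,\infty[$ of weighted norm at most $2K\nn f_{(\beta)}$. If
$\nn f_{(\beta)}$ is small, then by (i) and Gronwall's lemma it extends backwards
to $[0,T]$ with the stated bound.
\prfe

\begin{lemma}\label{solv}
\begin{itemize}
\item[{\rm(a)}]
Let $Z=Z_1\oplus Z_2$ with the sum norm, and let
\[
A(\zeta_1,\zeta_2)=(A_1\zeta_1+A_{12}\zeta_2,\,A_2\zeta_2)
\]
be independent of $t$. Assume that for some $\sigma>0$ and $C_0\ge1$,
\[
\dim Z_1,\ \nn{A_{12}},\ \nn{A_1+A_1^*}\le C_0,\qquad
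\nn{e^{tA_2}}\le C_0e^{\sigma|t|/4},
\]
where the adjoint refers to a Hilbert norm on $Z_1$ which is within a factor
$C_0$ of the given norm. Then $A$ is $(\beta,K)$-solvable for some
$\beta\in[\sigma/2,\sigma]$, with $K$ depending only on $C_0$ and $\sigma$.
\item[{\rm(b)}]
Let $\dim Z<\infty$, $\beta>0$, and let $\mathcal A$ be a compact set of matrices
without eigenvalues of real part $-\beta$. There is $K$ such that every $C^1$
path with $\mathrm{dist}(A(t),\mathcal A)+\nn{\dot A(t)}\le1/K$, $t\ge0$, is
$(\beta,K)$-solvable.
\item[{\rm(c)}]
If $A$ is $(\beta,K)$-solvable and $P$ is continuous with
$\nn{P(t)}\le1/(2K)$, then $A+P$ is $(\beta,2K)$-solvable.
\end{itemize}
\end{lemma}

\prf
Property (i) is clear in each case. For (a) take
$\zeta_2(t)=-\int_t^\infty e^{(t-t')A_2}f_2(t')\,dt'$. Choose
$\beta\in[\sigma/2,\sigma]$ such that $|\mathrm{Re}\,\lambda+\beta|\ge\sigma/(8C_0)$
for all eigenvalues $\lambda$ of $A_1$. In a suitable orthonormal basis of the
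complexified space $A_1$ is upper triangular. Its entries above the diagonal
are those of $A_1+A_1^*$ and hence bounded. We are left with a succession of
scalar equations $\dot z=\lambda z+\tilde f$, which we integrate from $0$ if
$\mathrm{Re}\,\lambda<-\beta$ and from $\infty$ otherwise. Finally we take the real
part of the solution.

Part (b) is classical, cf.\ \cite{Co}. Let $\Pi_A$ be the spectral projection
of $A$ for $\mathrm{Re}\,\lambda<-\beta$, and put $G_A(t)=e^{tA}\Pi_A$ for $t>0$ and
$G_A(t)=-e^{tA}(1-\Pi_A)$ for $t<0$. Near $\mathcal A$, both $G_A(t)$ and its
derivative in $A$ are bounded by $Ce^{-\beta t-c|t|}$ with some $c>0$. Thus
$\int_0^\infty G_{A(t)}(t-t')f(t')\,dt'$ solves the equation up to an error of
weighted norm at most $C\sup\nn{\dot A}\,\nn f_{(\beta)}$, which is removed by a
Neumann series. A Neumann series also gives (c).
\prfe

\section{Instability}

Our main result is the following.

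\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\Theta\subset\,]0,\infty[^3$ with the following
property. Let $\theta\in\Theta$, $1\le r<s$, $\epsilon>0$, and let $g\in X_s$ be a
homogeneous state. Then there are a non-negative solution
$R\in C([0,\infty[;X_s)$ of {\rm(\ref{vn})} and a homogeneous state
$g_\infty\in X_r\setminus X_s$ such that
\[
\nn{R(0)-g}_s<\epsilon,\qquad
\sup_{t\ge0}\nn{R(t)-g}_r<\epsilon,\qquad
\lim_{t\to\infty}\nn{R(t)-g_\infty}_r=0,
\]
and
\[
\lim_{t\to\infty}{\sum}_j\lambda_j\nn{\psi_j(t)}_{H^s}^2=\infty .
\]
\end{theorem}

\begin{remark}{\rm
\begin{itemize}
\item[(a)]
The equations of state in \cite{MRW} satisfy $f(\mu)\le C(1+\mu)^{-a}$ for
$\mu\ge0$, with some $a>7/2$. Hence $f(-\Delta)\in X_2$, and the theorem applies
with $s=2$ to all of them. For the Boltzmann and Fermi-Dirac equilibria, and
for $g=0$, it applies with every $s>1$. By (\ref{alg}) the electric field of
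our solutions tends to zero uniformly as $t\to\infty$.
\item[(b)]
The elements of $\Theta$ are extremely well approximated by rational points.
The proof shows that $\Theta$ contains $(1,1,\theta_3)$ for a dense $G_\delta$ set of
values $\theta_3$. It does not cover the cube itself or Dirichlet conditions,
and it gives no rate of growth.
\end{itemize}}
\end{remark}

Let $1\le r<s$, and let $g$ be a homogeneous state of finite rank. A solution
$y\in C([0,\infty[;X_s)$ of (\ref{vn}) is called an {\em $\epsilon$-cascade from $g$} if
\begin{equation}\label{casc}
\nn{y(t)-g}_r\le\epsilon,\qquad \nn{y(t)-g}_s\le\epsilon(1+t),\qquad t\ge0,
\end{equation}
and if $y(t)$ converges exponentially in $X_s$ to $g+\tilde h$, where $\tilde h$ is a
homogeneous state of finite rank with $\nn{\tilde h}_s\ge1$. The rate of
convergence may be arbitrarily small. Theorem~\ref{exist} in Section~5
provides a set $\Theta$ for which such cascades always exist. The next lemma
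appends a cascade to a given solution.

\begin{lemma}\label{glue}
Let $r\ge s-2$, and let $R\in C([0,\infty[;X_s)$ be a solution which converges
exponentially in $X_s$ to a homogeneous state $g$ of finite rank. There is a
constant $C$ such that for every $\epsilon$-cascade $y$ from $g$ with
$\epsilon\le1/C$ there is a solution $\tilde R\in C([0,\infty[;X_s)$ with
\[
\nn{\tilde R(t)-R(t)}_r\le C\epsilon,\qquad
\nn{\tilde R(t)-R(t)}_s\le C\epsilon(1+t),\qquad t\ge0,
\]
and $\tilde R(t)-y(t)\to0$ exponentially in $X_s$.
\end{lemma}

\prf
Let $\zeta_0=R-g$, so that $\nn{\zeta_0(t)}_s\le Ce^{-\sigma t}$ for some $\sigma>0$.
The function $\tilde R=y+\zeta$ solves (\ref{vn}) iff
$\dot\zeta=A_y\zeta+N(\zeta)$, where
\[
A_y\zeta=-i[-\Delta+V_y,\zeta]-i[V_\zeta,y],\qquad N(\zeta)=-i[V_\zeta,\zeta].
\]
We first work in $Z=X_r$. The operator $A_g$ couples only entries
$\zeta(p,q)$ with the same $k=p-q$, and on these entries the map
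$\zeta\mapsto[V_\zeta,g]$ has norm at most $C\jb k^{-2}$. Let $Z_1$ consist of the
finitely many entries with $\jb{p-q}\le k_0$ and with $p$ or $q$ in the support
of $g$, and let $Z_2$ consist of the others. Then $A_g$ has the form in
Lemma~\ref{solv}~(a), and $A_2$ differs from a generator of isometries by
$O(k_0^{-2})$. Choosing $k_0$ large we see that $A_g$ is $(\beta,K)$-solvable with
some $\beta\le\sigma$. By (\ref{alg}) and (\ref{casc}),
$\nn{A_{y(t)}-A_g}\le C\epsilon$. Since $\dot\zeta_0=A_g\zeta_0+N(\zeta_0)$,
Lemmas~\ref{solv}~(c) and \ref{correct} yield a solution $\zeta=\zeta_0+d$ with
\[
\nn{d(t)}_r\le C\epsilon e^{-\beta t}.
\]

To estimate $d$ in $X_s$ we write its equation as
\[
i\dot d=[-\Delta+V_y+V_\zeta,d]+F,\quad
F=[V_y+V_d,\zeta_0]+[V_d,y]+[V_{\zeta_0},y-g].
\]
Since $s\le r+2$ and $V_g=0$, we have $|V_y|_s\le C\epsilon$ and
$|V_d|_s\le C\epsilon e^{-\beta t}$. Hence $\nn{F(t)}_s\le C\epsilon(1+t)e^{-\beta t}$.
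Moreover, the evolution operator $\mathcal U(t,t')$ of the equation without $F$
has norm at most $Ce^{C\epsilon|t-t'|}$ on $X_r$ and on $X_s$. For small $\epsilon$
the decay of $d$ in $X_r$ gives
$d(t)=i\int_t^\infty\mathcal U(t,t')F(t')\,dt'$. This integral converges in $X_s$, so
\[
\nn{d(t)}_s\le C\epsilon(1+t)e^{-\beta t}.
\]
As $\tilde R-R=(y-g)+d$, all assertions follow.
\prfe

\noindent
{\bf Proof of Theorem~\ref{main}.\ \,}
Let $\Theta$ be the set from Theorem~\ref{exist}. Increasing $r$ if necessary, we
may assume $r\ge s-2$. Choose a homogeneous state $g_0$ of finite rank with
$\nn{g_0-g}_s<\epsilon/2$, and put $R_0(t)=g_0$. Lemma~\ref{glue} and
Theorem~\ref{exist} yield inductively solutions $R_j$ which converge
exponentially in $X_s$ to homogeneous states $g_j=g_{j-1}+\tilde h_j$ of finite
rank, where $\tilde h_j\ge0$, $\nn{\tilde h_j}_s\ge1$, and
\[
\nn{R_j(t)-R_{j-1}(t)}_r\le2^{-j-1}\epsilon,\qquad
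\nn{R_j(t)-R_{j-1}(t)}_s\le2^{-j-1}\epsilon(1+t).
\]
The $R_j$ are non-negative. They converge to a solution $R$, locally uniformly
in $X_s$ and uniformly on $[0,\infty[$ in $X_r$. This gives the two bounds in the
theorem. By uniform convergence, $R(t)\to g_\infty:=g_0+\sum_j\tilde h_j$ in $X_r$.
Finally, by Fatou's lemma,
\[
\liminf_{t\to\infty}{\sum}_p\jb p^{2s}R(t;p,p)\ge\nn{g_\infty}_s
\ge{\sum}_j\nn{\tilde h_j}_s=\infty .
\]
\prfe

\section{The resonant system}

We fix a rational point $\theta^0\in\,]0,\infty[^3$ and $M\in\N$. From now on
$p\cdot q$, $|p|$, and orthogonality refer to $\theta^0$. We put $\ev=(0,0,1)$ and
call $p$ {\em horizontal} if $p_3=0$. We build a finite set
$\Lambda\subset\mathbb{Q}^3$ of frequencies from three kinds of {\em blocks}.

\smallskip
\noindent
{\em The chain} is $Q=\{q_0,\dots,q_M\}$, with steps $k_\ell=q_\ell-q_{\ell-1}$. We
require its points to be rational, horizontal, distinct, and non-zero, with
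\begin{equation}\label{chain}
|q_0|<2,\qquad |k_\ell|<2,\qquad |q_{\ell-1}\cdot k_\ell|<|k_\ell|,\qquad |q_M|^2>M .
\end{equation}
We also require that no two different segments with end points in
$Q\cup\{0\}$ are parallel or perpendicular. The open conditions (\ref{chain})
hold for a spiral with $|q_0|=|k_\ell|=1$ and $k_\ell\perp q_{\ell-1}$, and a generic
small rational perturbation of it has all the properties.

\smallskip
\noindent
{\em The partners} are $B_\ell=\{c_\ell,c_\ell+k_\ell\}$, $1\le\ell\le M$. Here $c_\ell$ is a
rational point of the segment
\[
I_\ell=\{c\ \mbox{horizontal}\mid (c-q_{\ell-1})\cdot k_\ell=0,\ |c|<1\},
\]
which is non-empty by (\ref{chain}).

\smallskip
\noindent
{\em The pumps} consist of two blocks each. Fix rational horizontal vectors
$k_\ell^\perp\perp k_\ell$ with $|k_\ell^\perp|\ge2|k_\ell|$, such that $k_\ell^\perp\pm k_\ell/2$ is
parallel to none of the $k_j$. For a rational point $o_\ell\in I_\ell$ and a rational
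parameter $z_\ell\in\,]0,1]$ let $P_\ell^\pm=\{a_\ell^\pm,\,a_\ell^\pm+k_\ell,\,b_\ell^\pm\}$, where
\[
a_\ell^\pm=o_\ell\pm(\gamma_\ell+1)k_\ell^\perp,\qquad
b_\ell^\pm=o_\ell+\tfrac12k_\ell\pm(\gamma_\ell k_\ell^\perp+z_\ell\ev),
\]
and $\gamma_\ell\in\mathbb{Q}$ is defined by
$(2\gamma_\ell+1)|k_\ell^\perp|^2=\theta^0_3z_\ell^2-|k_\ell|^2/4$. Then $\gamma_\ell>-1$, and the
six points form three antipodal pairs on a sphere centered at $o_\ell+k_\ell/2$.
The vectors from $b_\ell^+$ to the other two points of $P_\ell^+$ are
$k_\ell^\perp-z_\ell\ev\mp k_\ell/2$. We write their common squared length as
$\rho_\ell|k_\ell|^2$, so that $\rho_\ell>4$.

\smallskip
A {\em link} is an ordered pair of different points of one block. It is
{\em oblique} if it contains a point $b_\ell^\pm$. We declare the following links to
be equivalent, and likewise their reverses:
\begin{equation}\label{equiv}
\begin{gathered}
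(q_\ell,q_{\ell-1})\sim(c_\ell+k_\ell,c_\ell)\sim(a_\ell^++k_\ell,a_\ell^+)
\sim(a_\ell^-+k_\ell,a_\ell^-),\\
(a_\ell^+,b_\ell^+)\sim(b_\ell^-,a_\ell^-+k_\ell),\qquad
(a_\ell^++k_\ell,b_\ell^+)\sim(b_\ell^-,a_\ell^-).
\end{gathered}
\end{equation}
Any other link is equivalent only to itself. Equivalent links $(p,q)$ and
$(p',q')$ are resonant, i.e., $p-q=p'-q'$ and $(p-q)\cdot(q'-q)=0$. We can
arrange that there are no further resonances:

\begin{lemma}\label{geom}
For any choice of the $z_\ell$, the points $c_\ell$ and $o_\ell$ can be chosen such
that the blocks are disjoint, their union $\Lambda$ does not contain $0$, and the
following holds. If $(p,q)$ is a link, $q'\in\Lambda\cup\{0\}$, and
$(p-q)\cdot(q'-q)=0$, then $(q'+p-q,q')$ is a link equivalent to $(p,q)$. In
particular, $(p-q)\cdot q\ne0$ for every link.
\end{lemma}

\prf
To a link $(p,q)$ we attach the plane through $q$ with normal $p-q$. We must
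ensure that these planes contain only those points of $\Lambda\cup\{0\}$ which are
listed in (\ref{equiv}). This holds for $Q\cup\{0\}$, which has no right angles.
We add the sets $B_\ell$ and $P_\ell^+\cup P_\ell^-$ one at a time. Each of them can slide
in the direction $k_\ell^\perp$.

Of the planes already present, only those attached to $(q_\ell,q_{\ell-1})$ and its
reverse are parallel to $k_\ell^\perp$, and they contain exactly the new points listed
in (\ref{equiv}). The only new planes are those of the new oblique links, and
they are transversal to $k_\ell^\perp$. Hence all but finitely many positions avoid
coincidences of points, as well as unwanted incidences between new points and
old planes or between old points and new planes.

It remains to check the oblique planes against the points of their own pump.
Take the center of the sphere as origin, and write $P_\ell^+=\{a,a',b\}$ with
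$b=b_\ell^+$ and $a,a'$ in either order. Let $d=a-b$. Then
\[
a\cdot d=-b\cdot d=|d|^2/2,\qquad a'\cdot d=(|d|^2-|k_\ell|^2)/2 .
\]
Since $|d|>2|k_\ell|>0$, the planes $\{x\cdot d=\pm|d|^2/2\}$ do not contain $\pm a'$.
\prfe

For a hermitian matrix $v$ on $\Lambda$ which is block diagonal we define
\[
W_v(p,q):=|p-q|^{-2}\sum_{(p',q')\sim(p,q)}v(p',q')
\]
if $(p,q)$ is a link, and $W_v(p,q):=0$ otherwise. Let $D$ be the diagonal matrix
with entries $p_3^2$. It equals $z_\ell^2$ at $b_\ell^\pm$ and vanishes elsewhere. The
{\em resonant system} is
\begin{equation}\label{res}
i\dot v=[D+W_v,v],
\end{equation}
and we denote its time variable by $\tau$. If we index the matrices by the names
of the points, then (\ref{res}) does not depend on $c_\ell$ and $o_\ell$, and its
coefficients are continuous in $z_\ell\in[0,1]$. We may therefore choose the $z_\ell$
first and apply Lemma~\ref{geom} afterwards.

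Diagonal matrices are equilibria of (\ref{res}). Let $h_\ell$ be the one with
entries $1$ at
\[
q_\ell,\quad c_1,\dots,c_\ell,\quad c_{\ell+1}+k_{\ell+1},\dots,c_M+k_M,
\]
with entries $\mu_j:=z_j^2\rho_j|k_j|^2$ at $b_j^\pm$ for $j\le\ell$, and with no other
non-zero entries. It describes the state after $\ell$ collisions.

\begin{lemma}\label{rescasc}
For every $\epsilon>0$ there are rational $z_1,\dots,z_M\in\,]0,1]$ and a solution $v$ of
{\rm(\ref{res})} such that $\nn{v(0)-h_0}_0<\epsilon$ and $v(\tau)\to h_M$ exponentially as
$\tau\to\infty$.
\end{lemma}

\prf
We construct inductively $z_\ell$ and solutions $v_\ell$ which converge exponentially
to $h_\ell$, vanish on the blocks $P_j^\pm$ with $j>\ell$, and satisfy
$\nn{v_\ell(0)-v_{\ell-1}(0)}_0<\epsilon/M$. We start with $v_0=h_0$. A vanishing block
stays zero and does not influence the others, so in step $\ell$ we discard the
pumps with $j>\ell$. We drop the index $\ell$ from $z,\rho,\mu,k,a^\pm,b^\pm,c$.
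Constants may depend on the previous steps but not on $z$.

\smallskip
\noindent
{\em One collision.}
For $\phi\in[0,\pi/2]$ let $y_\phi$ be the matrix obtained from $h_{\ell-1}$ by replacing
the blocks $Q$ and $B_\ell$ by the projections onto
\[
\cos\phi\,e_{q_\ell}+i\sin\phi\,e_{q_{\ell-1}}\qquad\mbox{and}\qquad
\cos\phi\,e_c+i\sin\phi\,e_{c+k}.
\]
Then $y_{\pi/2}=h_{\ell-1}$. Since $y_\phi(q_\ell,q_{\ell-1})+y_\phi(c+k,c)=0$, we have
$W_{y_\phi}=0$.

Let $y$ be the sum of $y_\phi$ and of the same matrix
\[
\mu\begin{pmatrix}1-\alpha_3&(\alpha_1-i\alpha_2)/2\\
(\alpha_1+i\alpha_2)/2&\alpha_3\end{pmatrix}
\]
in each of the two blocks $P_\ell^\pm$. Here the $\alpha_j$ are real, and the matrix acts
on the plane with basis $e_{b^\pm}$, $(e_{a^\pm}+e_{a^\pm+k})/\sqrt2$. By (\ref{equiv}),
$W_y$ equals $z^2\alpha_1/\sqrt2$ on the oblique links of this pump, $z^2\rho\alpha_3$ on
the class of $(q_\ell,q_{\ell-1})$ and on its reverse, and zero elsewhere. So $D+W_y$
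preserves the two planes and acts on each of them as
\[
z^2\begin{pmatrix}1&\alpha_1\\ \alpha_1&\rho\alpha_3\end{pmatrix}.
\]
If a prime denotes the derivative with respect to $z^2\tau$, then $y$ solves
(\ref{res}) provided that
\[
\alpha_1'=-(1-\rho\alpha_3)\alpha_2,\quad
\alpha_2'=-(1+(\rho-4)\alpha_3)\alpha_1,\quad
\alpha_3'=-\alpha_1\alpha_2,\quad
\phi'=-\rho\alpha_3 .
\]
The first three equations have the homoclinic solution
\[
\alpha_1=\frac{\sin\chi}{\sqrt\rho},\quad
\alpha_3=\frac{1-\cos\chi}{\rho},\quad
\alpha_2=\sqrt{2\alpha_3+(\rho-4)\alpha_3^2},\quad
\chi'=-\sqrt\rho\,\alpha_2 ,
\]
where $\chi$ decreases from $2\pi$ to $0$ and approaches $0$ exponentially. Since
$|\chi'|\le\sqrt8$,
\[
\int_\R\rho\alpha_3\ge\frac1{\sqrt8}\int_0^{2\pi}(1-\cos\chi)\,d\chi>\frac\pi2 .
\]
We shift the time such that $\int_0^\infty\rho\alpha_3=\pi/2$ and put
$\phi=\int_{z^2\tau}^\infty\rho\alpha_3$. The resulting solution $y(\tau)$ converges
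exponentially to $h_\ell$, and for $\tau\ge0$,
\begin{equation}\label{slow}
\nn{y(\tau)-y_{\phi(\tau)}}_0+\nn{\dot y(\tau)}_0\le Cz^2,\qquad
\nn{y(\tau)-h_{\ell-1}}_0\le Cz^2(1+\tau).
\end{equation}

\smallskip
\noindent
{\em The spectrum along the collision.}
The linearization of (\ref{res}) at $y$ is
\[
A_y\zeta=-i[D+W_y,\zeta]-i[W_\zeta,y].
\]
Let $\mathcal A$ be the compact set of the operators $A_{y_\phi}$, $0\le\phi\le\pi/2$, with
the coefficients taken at $z=0$. These operators preserve the space of matrices
with only oblique entries, and also the space of matrices without oblique
entries. On the first space they do not depend on $\phi$. On the second space
$A_{y_\phi}\zeta=-i[W_\zeta,y_\phi]$. The symmetric form $\Tr(\zeta W_\zeta)$ is conserved by
this linear flow, because $\Tr([W_\zeta,y_\phi]W_\zeta)=0$. Moreover,
\[
\Tr(\zeta W_\zeta)=\sum_{\mathrm{classes}}|p-q|^{-2}
\Bigl|\sum_{(p',q')\sim(p,q)}\zeta(p',q')\Bigr|^2\ge C^{-1}\nn{W_\zeta}_0^2 .
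\]
So $W_\zeta$ stays bounded, $\zeta$ grows at most linearly in either time direction,
and the spectrum on the second space is imaginary. Altogether the real parts
of the eigenvalues of the elements of $\mathcal A$ form a finite set.

\smallskip
\noindent
{\em Joining the collisions.}
Let $\zeta_0=v_{\ell-1}-h_{\ell-1}=O(e^{-\sigma\tau})$. Choose $\beta\in\,]0,\sigma[$ such that $-\beta$
is not in that finite set. By (\ref{slow}) and Lemma~\ref{solv}~(b), $A_{y(\tau)}$ is
$(\beta,K)$-solvable for all small $z$, with $K$ independent of $z$. The function
$y+\zeta$ solves (\ref{res}) iff $\dot\zeta=A_y\zeta-i[W_\zeta,\zeta]$, and $\zeta_0$ solves this
equation up to the error
\[
(A_{h_{\ell-1}}-A_{y(\tau)})\zeta_0=O\bigl(z^2(1+\tau)e^{-\sigma\tau}\bigr).
\]
Lemma~\ref{correct} yields a solution $v_\ell=y+\zeta_0+O(z^2e^{-\beta\tau})$. It converges
exponentially to $h_\ell$, and $v_\ell(0)=v_{\ell-1}(0)+O(z^2)$. A sufficiently small
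rational $z$ completes the step.
\prfe

\section{Existence of cascades}

It remains to prove the result which was used in Section~3.

\begin{theorem}\label{exist}
There is a dense $G_\delta$ set $\Theta\subset\,]0,\infty[^3$ such that for $\theta\in\Theta$,
$1\le r<s$, $\epsilon>0$, and every homogeneous state $g$ of finite rank there is an
$\epsilon$-cascade from $g$.
\end{theorem}

\prf
We show that for each rational $\theta^0\in\,]0,\infty[^3$ and each integer $\nu\ge2$
there is $\delta>0$ with the following property. A $(1/\nu)$-cascade from $g$
exists whenever
\begin{equation}\label{cone}
\theta=\theta^0+\eta\vartheta,\qquad 0<\eta<\delta,\qquad |\vartheta-\ev|<\delta,
\end{equation}
$1\le r\le s-1/\nu$, $s\le\nu$, and
\[
g=\sum_{j\in J}g_j|e_j\rangle\langle e_j|,\qquad
J\subset\{j\in\Z^3\mid\jb j\le\nu\},\qquad 1/\nu\le g_j\le\nu .
\]
The union $\Theta_\nu$ of the sets (\ref{cone}) over all $\theta^0$ is open and dense, so
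$\Theta=\bigcap_\nu\Theta_\nu$ is then as required.

\smallskip
\noindent
{\em Choice of the scales.}
The matrix $h_0$ occupies $M+1$ points with $|p|<3$. Hence $\nn{h_0}_\nu\le C_1M$,
where $C_1$ depends only on $\theta^0$ and $\nu$. Put $c_1=1/\max_j\theta_j^0$ and fix $M$ so
large that
\begin{equation}\label{gain}
2(C_1M+2)(c_1M)^{-s}\le\frac1{2\nu},\qquad 1+\frac1\nu\le s\le\nu .
\end{equation}
Once the chain and the vectors $k_\ell^\perp$ are fixed, $\Lambda$ lies in a fixed bounded
set. So Lemmas~\ref{rescasc} and \ref{geom} provide $\Lambda$ and a solution $v$ of
(\ref{res}) such that, with $h=h_M$ and some $\sigma>0$,
\[
\nn{v(0)}_\nu\le C_1M+1,\qquad \nn{v(\tau)-h}_0+\nn{\dot v(\tau)}_0\le Ce^{-\sigma\tau}.
\]
Choose $d_0\in\N$ with $\Lambda\subset\Gamma:=d_0^{-1}\Z^3$. From now on constants may depend on
all these objects, but not on $\delta,\eta,\vartheta,r,s,g$.

Let $L$ be the smallest positive multiple of $d_0$ with
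$\eta L^{2s+4}(c_1M)^s\ge1$, and put $m=\eta L^4$. As $\delta\to0$ we have $L\to\infty$ and
$m\to0$ uniformly. For small $\delta$,
\begin{equation}\label{mass}
1\le mL^{2s}(c_1M)^s\le2 .
\end{equation}

\smallskip
\noindent
{\em The rescaled equations.}
With $\tau=mL^{-2}t$ we look for a solution of the form
\[
y=\sum_{j\in J}g_j|\psi_j\rangle\langle\psi_j|
+m\sum_{p,q\in\Gamma}u(\tau;p,q)\,|e_{Lp}\rangle\langle e_{Lq}|,
\]
\[
\psi_j=e^{ijx-i|j|_\theta^2t}\bigl(1+m\varphi_j(\tau,Lx)\bigr),\qquad
V_y=mL^{-2}w(\tau,Lx),
\]
where $\varphi_j$ and $w$ have frequencies in $\Gamma$. Let $\mathcal E_\theta$ be the diagonal
matrix with entries $\eta^{-1}|p|_\theta^2$. Then $y$ solves (\ref{vn}) if
\begin{align}
i\dot u&=[\mathcal E_\theta+w,u],\label{ueq}\\
i\partial_\tau\hat\varphi_j(k)&=\eta^{-1}\bigl(|k|_\theta^2+2j\cdot_\theta k/L\bigr)\hat\varphi_j(k)
+m^{-1}\hat w(k)+\widehat{w\varphi_j}(k),\label{phieq}\\
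w&=(-\Delta)^{-1}\Bigl(n_u+{\sum}_jg_j\bigl(\varphi_j+\bar\varphi_j+m|\varphi_j|^2\bigr)\Bigr),
\label{weq}
\end{align}
where $(-\Delta)^{-1}$ annihilates constants. We regard this as an equation for
$(u-h,\varphi)$ in $Z=X_{\nu+1}\times Y_\nu^J$. By (\ref{alg}) its terms of degree two and
three are uniformly bounded polynomial maps on $Z$. Here the factor $m^{-1}$ in
(\ref{phieq}) is cancelled by the factor $m$ in (\ref{weq}). The linear terms,
however, contain the large factors $\eta^{-1}$ and $m^{-1}$.

\smallskip
\noindent
{\em The linear response of the background.}
For $k\in\Gamma\setminus\{0\}$ we collect $\hat\varphi_j(k)$ and $\overline{\hat\varphi_j(-k)}$ in a
vector $\xi(k)$. Its components are indexed by $\alpha=(j,+)$ and $\alpha=(j,-)$
respectively. For $\alpha=(j,\pm)$ put
\[
g_\alpha=g_j,\quad \kappa_\alpha=\pm1,\quad
\omega_\alpha^\theta=\kappa_\alpha|k|_\theta^2+2j\cdot_\theta k/L,\quad
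(b_k^\theta)_\alpha=\kappa_\alpha m^{-1}|k|_\theta^{-2}.
\]
The linear part of (\ref{phieq}) vanishes for $k=0$, and for $k\ne0$ it reads
\[
i\dot\xi(k)=H_k^\theta\xi(k)+b_k^\theta\,\hat n_u(k),\qquad
H_k^\theta\xi:=(\eta^{-1}\omega_\alpha^\theta\xi_\alpha)_\alpha+b_k^\theta\,{\sum}_\alpha g_\alpha\xi_\alpha .
\]
The matrix $H_k^\theta$ is self-adjoint for the Hilbert norm with square
\begin{equation}\label{energy}
|k|_\theta^{-2}\Bigl({\sum}_\alpha g_\alpha\kappa_\alpha\omega_\alpha^\theta|\xi_\alpha|^2
+L^{-4}|k|_\theta^{-2}\Bigl|{\sum}_\alpha g_\alpha\xi_\alpha\Bigr|^2\Bigr).
\end{equation}
Indeed, $\eta H_k^\theta$ is the product of $\mathrm{diag}(\kappa_\alpha/g_\alpha)$ with the matrix of
the form in parentheses. For large $L$ we have
$1/2\le\kappa_\alpha\omega_\alpha^\theta/|k|_\theta^2\le2$ for all $k\ne0$, so this norm is uniformly
equivalent to the Euclidean one.

\smallskip
\noindent
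{\em Screening.}
We remove the large term $b_k^\theta\hat n_u(k)$ by a bounded change of variables. For
$p,q\in\Gamma$ with $k=p-q\ne0$ put $\omega=|p|^2-|q|^2$. We seek a real vector $\xi^{pq}$ with
\begin{equation}\label{screen}
(\omega_\alpha^{\theta^0}-\omega)\,\xi^{pq}_\alpha
+\kappa_\alpha L^{-4}|k|^{-2}\Bigl(1+{\sum}_{\alpha'}g_{\alpha'}\xi^{pq}_{\alpha'}\Bigr)=0
\quad\mbox{for all }\alpha .
\end{equation}
Since $\theta^0$ is rational, each number $\omega_\alpha^{\theta^0}-\omega$ either vanishes or has
modulus at least $1/(CL)$. If none of them vanishes we call $(p,q)$
{\em regular}. In this case a Neumann series solves (\ref{screen}), with
$|\xi^{pq}_\alpha|\le CL^{-3}|k|^{-2}$. Otherwise we pick one $\alpha$ with
$\omega_\alpha^{\theta^0}=\omega$, put $\xi^{pq}_\alpha=-1/g_\alpha$, and let the other components
vanish. Equation (\ref{screen}) is invariant under exchanging $p$ with $q$ and
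$(j,+)$ with $(j,-)$, and we make our choices compatible with this symmetry.

Define
\[
T^{pq}:=\bigl(H_k^\theta-\eta^{-1}(|p|_\theta^2-|q|_\theta^2)\bigr)\xi^{pq}+b_k^\theta .
\]
By (\ref{screen}) this expression vanishes if $\theta$ is replaced by $\theta^0$. Since
$b_k^\theta-b_k^{\theta^0}=O(\eta/m)$,
\[
T^{pq}_\alpha=(\omega_\alpha^\vartheta-|p|_\vartheta^2+|q|_\vartheta^2)\,\xi^{pq}_\alpha+O(L^{-4}).
\]
For a regular pair this is $O(L^{-3}\jb p\jb q)$. For any other pair consider the
index $\alpha$ picked above. If $\alpha=(j,+)$, then $\omega>0$, so $|k|\le2|p|$, and the
factor in parentheses equals $2k\cdot_\vartheta(j/L-q)$. If $\alpha=(j,-)$, then
$|k|\le2|q|$, and the factor equals $2k\cdot_\vartheta(j/L-p)$. In all cases
\[
|\xi^{pq}_\alpha|\le C,\qquad |T^{pq}_\alpha|\le C\jb p\jb q .
\]
Identifying $\varphi$ with $\xi$, we obtain uniformly bounded operators
$S,T:X_{\nu+1}\to Y_\nu^J$ from
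\[
(Su)(k)=\sum_{p-q=k}u(p,q)\,\xi^{pq},\qquad
(Tu)(k)=\sum_{p-q=k}u(p,q)\,T^{pq},\qquad k\ne0,
\]
and $(Su)(0)=(Tu)(0)=0$. By the definition of $T^{pq}$,
\begin{equation}\label{hom}
H^\theta Su+b^\theta\hat n_u=S[\mathcal E_\theta,u]+Tu .
\end{equation}

\smallskip
\noindent
{\em The linearized system is uniformly solvable.}
In the variable $\zeta=(u-h,\varphi-Su)$ the system takes the form
$\dot\zeta=(A^0+A')\zeta+N(\zeta)$, with $N$ as in Lemma~\ref{correct}. By (\ref{hom}),
\[
A^0(\tilde u,\tilde\xi)=-i\bigl([\mathcal E_\theta,\tilde u],\,H^\theta\tilde\xi+T\tilde u\bigr),\qquad
A'\zeta=\bigl(-i[w_1,h],\,S(i[w_1,h])\bigr),
\]
where $w_1$ is the linear part of $w$. Both operators couple only components
with the same $k$. By (\ref{energy}) and the triangular form of $A^0$ we have
$\nn{e^{\tau A^0}}\le C(1+|\tau|)$. Since $|w_1|_{\nu+2}\le C\nn\zeta$, while
$\nn{A'\zeta}\le C|w_1|_{\nu+1}$, the operator $A'$ has norm at most $C/\jb k$ on the
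components with a given $k$.

Let $Z_1$ consist of the $\tilde\xi(k)$ with $\jb k\le k_0$ and of the entries
$\tilde u(p,q)$ with $\jb{p-q}\le k_0$ and $p$ or $q$ in $\Lambda$. Let $Z_2$ consist of the
other components. Then $A^0+A'$ has the form in Lemma~\ref{solv}~(a), and
$A_{12}$ is uniformly bounded. The operator $A_2$ differs by $O(1/k_0)$ from the
generator of a group of norm at most $C(1+|\tau|)$, with $C$ independent of $k_0$.
We fix $k_0$ so large that $\nn{e^{\tau A_2}}\le Ce^{\sigma|\tau|/4}$. On $Z_1$ we use the
Euclidean norm for $\tilde u$ and $\tilde\xi(0)$, and (\ref{energy}) for the other
components. Only $T$ and $A'$ contribute to $A_1+A_1^*$, which is therefore
uniformly bounded. Thus $A^0+A'$ is $(\beta,K)$-solvable with
$\beta\in[\sigma/2,\sigma]$ and a uniform $K$.

\smallskip
\noindent
{\em An approximate solution.}
Let $U=e^{-i\tau\mathcal E_{\theta^0}}$ and $u_0=UvU^*$, and let $w_0$ be the potential of $u_0$
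computed with $\theta^0$. In $U^*w_0U$, the entry $v(p,q)$ of a link couples
$q'\in\Lambda$ to $q'+p-q$ with the phase factor $e^{i\lambda\tau/\eta}$, where
$\lambda=2(p-q)\cdot(q'-q)$. By Lemma~\ref{geom} the terms with $\lambda=0$ are exactly those
of $W_v$. Hence
\[
U^*[w_0,u_0]U=[W_v,v]+\sum_{\lambda\ne0}e^{i\lambda\tau/\eta}F_\lambda(\tau).
\]
The sum is finite, and the $F_\lambda$ are finite matrices which do not depend on
$\eta$. They satisfy $F_\lambda^*=-F_{-\lambda}$ and $F_\lambda,\dot F_\lambda=O(e^{-\sigma\tau})$. We take
\[
u=u_0+u_1,\qquad
u_1=-U\sum_{\lambda\ne0}\frac\eta\lambda\,e^{i\lambda\tau/\eta}F_\lambda\,U^*,\qquad
\varphi=Su_0 .
\]
By the last assertion of Lemma~\ref{geom}, $|p|^2-|q|^2\ne\pm|p-q|^2$ for every link.
So all links are regular for large $L$, and $S$ and $T$ are $O(L^{-3})$ on block
diagonal matrices. In particular, $\varphi$ and $w-w_0$ are $O(L^{-3}e^{-\sigma\tau})$; recall
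that $\eta\le L^{-4}$.

In (\ref{ueq}) the resonant terms cancel by (\ref{res}), and the oscillating terms
cancel by the choice of $u_1$. As $\mathcal E_\theta-\mathcal E_{\theta^0}=D+O(\delta)$ on $\Lambda$, and
diagonal matrices commute with $h$, the remaining error is
$O((\delta+L^{-3})e^{-\sigma\tau})$.

In (\ref{phieq}) we use (\ref{hom}). The error consists of $Tu_0$, of $S$ applied to
the block diagonal matrix $i\dot u_0-[\mathcal E_\theta,u_0]=O(e^{-\sigma\tau})$, of
$b^\theta\hat n_{u_1}=O(\eta m^{-1}e^{-\sigma\tau})$, and of nonlinear terms which contain a
factor $\varphi$. Each of these is $O(L^{-3}e^{-\sigma\tau})$.

Only a fixed finite set of frequencies is involved, so these bounds hold in
$Z$. They persist in the variable $\zeta$ because $S$ is bounded. For small $\delta$,
Lemma~\ref{correct} now yields an exact solution of (\ref{ueq})--(\ref{weq}) with
\begin{equation}\label{exact}
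\nn{u(\tau)-u_0(\tau)}_{\nu+1}+{\sum}_j|\varphi_j(\tau)|_\nu
\le C(\delta+L^{-3})e^{-\beta\tau}\le e^{-\beta\tau}.
\end{equation}

\smallskip
\noindent
{\em $y$ is a $(1/\nu)$-cascade.}
By (\ref{exact}), $y(t)$ converges exponentially in $X_s$ to $g+\tilde h$, where
$\tilde h=m\sum_ph(p,p)|e_{Lp}\rangle\langle e_{Lp}|$. Since $h(q_M,q_M)=1$, (\ref{chain}) and
(\ref{mass}) give
\[
\nn{\tilde h}_s\ge m\jb{Lq_M}^{2s}\ge mL^{2s}(c_1M)^s\ge1 .
\]
For $a\in\{r,s\}$ the form of $y$ and (\ref{exact}) imply
\[
\nn{y(t)-g}_a\le mL^{2a}\nn{u(\tau)}_\nu+CmL^a,\qquad
\nn{u(\tau)}_\nu\le C_1M+2+C\min\{\tau,1\}.
\]
By (\ref{gain}), (\ref{mass}), and $\tau\le L^{-2}t$ it follows that
\[
\nn{y(t)-g}_r\le CL^{-2/\nu},\qquad
\nn{y(t)-g}_s\le\frac1{2\nu}+CL^{-1}(1+t).
\]
For small $\delta$ this is (\ref{casc}) with $\epsilon=1/\nu$.
\prfe

\end{document}
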